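# Finite-time blow-up for the Beris–Edwards model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the Beris–Edwards model for nematic liquid crystals can become singular in finite time without any external force. The result holds in $\mathbb R^4$ for every flow-alignment parameter $0<|\xi|<1$ and every Landau–de Gennes potential, provided that the viscosity is large and the relaxation is slow. It extends to all higher even dimensions for suitable $\xi$. The data are smooth, rapidly decreasing and of arbitrarily small energy. The velocity blows up at the self-similar rate, while the order tensor stays physical and becomes discontinuous. The same method gives blow-up in $\mathbb R^3$ when the elastic energy contains the usual cubic term.

## 1 Introduction

We ask whether smooth solutions of the Beris–Edwards model [5] exist for all time. The system is

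$$
\begin{cases}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=\operatorname{Div}\big(\mathbb T(Q,\mathbb H)-\nabla Q\odot\nabla Q\big)&\text{in }(0,T)\times\mathbb R^N,\\
\partial_tQ+(u\cdot\nabla)Q-S(\nabla u,Q)=\Gamma\,\mathbb H&\text{in }(0,T)\times\mathbb R^N,\\
\operatorname{div}u=0&\text{in }(0,T)\times\mathbb R^N.
\end{cases}\tag{1.1}
$$

Here $u$ is the velocity, $p$ is the pressure, and the order tensor $Q$ is a symmetric traceless $N\times N$ matrix. The constants $\nu,\Gamma>0$ are the viscosity and the relaxation rate. Let $M=Q+Id/N$, and let $D,W$ be the symmetric and skew parts of a matrix $K$. Then

$$
\begin{aligned}
S(K,Q)&=(\xi D+W)M+M(\xi D-W)-2\xi(Q:D)M,\\
\mathbb T(Q,\mathbb H)&=-\xi(\mathbb HM+M\mathbb H)+2\xi(Q:\mathbb H)M+Q\mathbb H-\mathbb HQ,\\
\mathbb H&=\Delta Q-f(Q),\qquad f(Q)=aQ-b\Big(Q^2-\frac{|Q|^2}{N}Id\Big)+c|Q|^2Q,
\end{aligned}
$$

with $\xi,a,b,c\in\mathbb R$. The energy law rests on the identity

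$$
\mathbb T(Q,H):K=-S(K,Q):H\qquad\text{for }\operatorname{tr}K=0,\quad H=H^T,\quad\operatorname{tr}H=0.\tag{1.2}
$$

Global weak solutions were constructed by Paicu and Zarnescu [21] and by Abels, Dolzmann and Liu [1]. Du, Hu and Wang [8] proved partial regularity for $\xi=0$. Cavaterra, Rocca, Wu and Xu [6] showed that periodic planar solutions are globally regular for every $\xi$.

In higher dimensions strong solutions are known for short times or small data. Murata and Shibata [19] treated $\mathbb R^N$ for all $N\ge3$, and Hieber, Hussein and Wrona [12] treated bounded domains. Barbera and Murata [3] proved $L^p$-$L^q$ maximal regularity and local existence for small data in $\mathbb R^N_+$, $N\ge2$. For $N=2,3$, the smallness was removed from the local theory in [4].

Singularities are known for related models. For the simplified Ericksen–Leslie system they were found in [13, 17] and come from the constraint that the director has unit length. Iyer, Xu and Zarnescu [14] found blow-up for large data in a planar $Q$-tensor gradient flow with a cubic elastic term, and asked about the role of physicality of the data. For the Navier–Stokes equations, blow-up with a smooth force was obtained by OpenAI. Lei and Ren [18] give a proof, and also report an announcement of unforced blow-up by Alpöge and Buckmaster. Navier–Stokes flows solve (1.1) with $Q=0$ when $\xi=0$, but this reduction fails for $\xi\neq0$. We know of no earlier singular solution of (1.1) with $\xi\ne0$ and $c>0$, in any dimension.

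### 1.1 Notations

We use $(\nabla u)_{jk}=\partial_ku_j$, $(\operatorname{Div}A)_j=\sum_k\partial_kA_{jk}$, $(\nabla Q\odot\nabla Q)_{jk}=\partial_jQ:\partial_kQ$, and $\langle y\rangle=(1+y^2)^{1/2}$. The notation $f\lesssim g$ means $f\le Cg$, and $f\sim g$ means $f\lesssim g\lesssim f$.

A tensor $Q$ is *physical* if $Q+Id/N$ is positive definite. The physical tensors form a bounded open convex set containing $0$. A function on $[0,T)\times\mathbb R^N$ is *rapidly decreasing* if it is smooth and all its derivatives decay faster than any power of $|x|$, uniformly on compact time intervals.

We set

$$
L=\partial_r^2+\frac{N-1}{r}\partial_r-\frac{2N}{r^2},\qquad d=N+4.
$$

Then $L(r^2\Phi)=r^2\Delta\Phi$ when $\Phi(r)$ is regarded as a radial function on $\mathbb R^d$. A *smooth radial* function is a smooth function of $r^2$.

### 1.2 Main results

For $0<|\xi|<1$ put $\tau_*=2(1+\xi^2)/(1-\xi^2)$. We will assume

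$$
2N\,\frac{(N-2)\tau_*-(N-4)}{\tau_*+N-2}>\frac{(N-2)^2}{4}.\tag{1.3}
$$

For $N\ge4$ the fraction on the left is at least $1$ and tends to $N-2$ as $|\xi|\to1$. Hence **(1.3) holds for all $0<|\xi|<1$ if $N=4,6,8,10$**, and for $|\xi|$ close to $1$ in every higher dimension.

**Theorem 1.2.1.** *Let $N\ge4$ be even and let $0<|\xi|<1$ satisfy (1.3). There is $\varepsilon_0=\varepsilon_0(N,\xi)>0$ such that the following holds whenever $\nu^{-2}\le\varepsilon_0$ and $\Gamma\nu\le\varepsilon_0$.*

*(i) For $a=b=c=0$, system (1.1) has a smooth backward self-similar solution*

$$
u_T=\frac1{\sqrt{T-t}}\,u_*\Big(\frac{x}{\sqrt{T-t}}\Big),\qquad Q_T=Q_*\Big(\frac{x}{\sqrt{T-t}}\Big).
$$

*Here $u_*\not\equiv0$, $Q_*(0)=0$ and $|u_*|+|\nabla Q_*|\lesssim\langle |y|\rangle^{-1}$. The limit $Q_\infty(e)=\lim_{s\to\infty}Q_*(se)$, $|e|=1$, exists and is not constant.*

*(ii) Let $a,b,c\in\mathbb R$ and $\delta>0$. There are $T\in(0,\delta)$ and a rapidly decreasing solution of (1.1) on $[0,T)$ such that $Q$ stays in a compact set of physical tensors,*

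$$
\|u(0)\|_{L^2}+\|Q(0)\|_{H^1}\le\delta,
$$

*and*

$$
\sup_{0\le t<T}\Big(\|u(t)-u_T(t)\|_{L^\infty}+\|\nabla Q(t)-\nabla Q_T(t)\|_{L^\infty}\Big)<\infty .
$$

*In particular $\|u(t)\|_{L^\infty}\sim\|\nabla Q(t)\|_{L^\infty}\sim(T-t)^{-1/2}$ as $t\to T$, and $Q(T)$ is discontinuous at the origin.*

So the smallness assumption of the global theory cannot be removed in these dimensions. Neither small energy nor physicality can replace it. Part (i) contrasts with the Liouville theorems for Leray's self-similar solutions of the three-dimensional Navier–Stokes equations [20, 22].

For the second result we add the term $\frac{L_4}{2}\sum_{j,k}Q_{jk}\,\partial_jQ:\partial_kQ$ to the elastic density $\frac12|\nabla Q|^2$, as in [2, 14]. Then $-\mathbb H$ is the symmetric traceless variational derivative of the new free energy, and $\nabla Q\odot\nabla Q$ becomes $(\nabla Q\odot\nabla Q)(Id+L_4Q)$.

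**Theorem 1.2.2.** *Let $N=3$, $L_4\neq0$, $\nu,\Gamma>0$ and $\xi,a,b,c\in\mathbb R$. The model with cubic elastic term has a rapidly decreasing solution on some interval $[0,T)$ such that $u=0$, $Q$ is bounded, $Id+L_4Q$ is uniformly positive definite, and $\|\nabla Q(t)\|_{L^\infty}\sim(T-t)^{-1/2}$ as $t\to T$. There is an absolute constant $\varkappa_*\in(2,3)$ such that, for $L_4>\varkappa_*$, the solution can be taken to stay in a compact set of physical tensors.*

For $\varkappa_*<L_4<3$ the elastic energy is thus uniformly elliptic on all physical tensors, and physical solutions still blow up.

We do not settle the case $N=3$, $L_4=0$. Theorem 1.2.1 also does not cover the values $\nu=\Gamma=1$ used in [3], and we make no claim about stability or boundaries.

The mechanism of Theorem 1.2.1 is hydrodynamic. In a swirling flow with unitary symmetry, shear moves $Q$ along closed orbits of the kind found by Jeffery [15]. If inertia and relaxation are neglected, the position on the orbit of the isotropic state solves an equation of equivariant harmonic map type. Condition (1.3) makes its equator unstable, which is the source of the self-similar harmonic map flows of Fan [9] and Gastel [11]. Our shooting argument follows that idea. The main difficulty is that inertia and relaxation are singular perturbations with the same scaling as the leading terms. To pass to finite energy we adjust finitely many unstable modes. This is the Lyapunov–Perron principle, used for semilinear blow-up profiles in [7].

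Section 2 reduces (1.1) to a radial parabolic system. Section 3 constructs the profile, and Section 4 turns a profile into a solution of finite energy. The theorems are proved in Section 5.

## 2 Equivariant solutions

### 2.1 The reduced system

Let $N\ge4$ be even, and fix an orthogonal matrix $J$ with $J^2=-Id$. Put $r=|x|$, $e_1=x/r$, $e_2=Je_1$ and $\Pi=e_1\otimes e_1+e_2\otimes e_2$. The matrices

$$
E_1=\frac{e_1\otimes e_1-e_2\otimes e_2}{\sqrt2},\qquad E_2=\frac{e_1\otimes e_2+e_2\otimes e_1}{\sqrt2},\qquad E_3=\frac{\Pi-\frac2NId}{|\Pi-\frac2NId|}
$$

are orthonormal. They span the symmetric traceless matrices which commute with $\Pi$ and are scalar on $\ker\Pi$. We identify $\sum q_iE_i$ with $q\in\mathbb R^3$. The maps $f$ and

$$
V(Q):=S(e_2\otimes e_1,Q)
$$

preserve this space and act on it as polynomial maps of $q$, independent of $x$. We look for solutions of the form

$$
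Q=\sum_{i=1}^3q_i(t,r)E_i,\qquad u=r^{-N}\partial_r\big(r^N\psi(t,r)\big)\,e_2.\tag{2.1}
$$

**Proposition 2.1.1.** *Let $U=(q,\psi)=r^2\Phi$, with $\Phi$ smooth radial, solve*

$$
\partial_tU=\mathbb A(U)\big(LU-(f(q),0)\big),\qquad \mathbb A(U)=\begin{pmatrix}\Gamma\,Id&V(q)\\-V(q)^T&\nu\end{pmatrix}.\tag{2.2}
$$

*Then (2.1) is a smooth solution of (1.1) for a suitable pressure. It is rapidly decreasing if $\Phi$ is.*

*Proof.* The entries of $r^2E_i$ are harmonic quadratic polynomials. Hence $Q$ is smooth and $\mathbb H=Lq-f(q)$. Moreover $u=\Omega(t,r)Jx$ with $\Omega$ smooth radial and $r\partial_r\Omega=L\psi$. Thus

$$
\operatorname{div}u=0,\qquad \nabla u=\Omega J+(L\psi)\,e_2\otimes e_1 .
$$

Both fields are equivariant under the group $U(N/2)$ of orthogonal maps commuting with $J$. Equivariance under $e^{sJ}$ gives

$$
(Jx\cdot\nabla)Q=JQ-QJ=S(J,Q).\tag{2.3}
$$

So the equation for $Q$ is $\partial_tq=\Gamma\mathbb H+V(q)L\psi$, the first line of (2.2).

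An equivariant vector field has the form $G_1(r)e_1+G_2(r)e_2$, since the stabilizer of $x$ fixes no nonzero vector of $\ker\Pi$. We compute the $e_2$-component of each term in the momentum equation. First,

$$
\partial_tu=r^{-N}\partial_r(r^N\partial_t\psi)e_2,\qquad\Delta u=r^{-N}\partial_r(r^NL\psi)e_2,\qquad(u\cdot\nabla)u=-\Omega^2x .
$$

Next we test the elastic force with $\varphi=\eta(r)Jx$, where $\eta\in C_c^\infty(0,\infty)$. Up to a gradient, $\operatorname{Div}(\nabla Q\odot\nabla Q)$ equals $(\partial_jQ:\mathbb H)_j$. By (1.2) and (2.3),

$$
\int\operatorname{Div}(\mathbb T-\nabla Q\odot\nabla Q)\cdot\varphi\,dx=\int\big(S(\nabla\varphi,Q)-(\varphi\cdot\nabla)Q\big):\mathbb H\,dx=\int r\eta'\,V\cdot\mathbb H\,dx .
$$

The $e_2$-component of this force is therefore $-r^{-N}\partial_r(r^NV\cdot\mathbb H)$. The total $e_2$-component vanishes because $\partial_t\psi=\nu L\psi-V\cdot\mathbb H$. What remains is a smooth field $G_1(r)e_1$, which is a gradient. If $\Phi$ is rapidly decreasing, we normalize the pressure to vanish at infinity. ∎

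The off-diagonal blocks of $\mathbb A$ cancel in the quadratic form, so $\mathbb A\zeta\cdot\zeta\ge\min(\Gamma,\nu)|\zeta|^2$. Thus (2.2) is parabolic.

### 2.2 The orbit of the isotropic state

We say that two functions $k,\sigma$ on $\mathbb R$ satisfy **(H)** if they are smooth and bounded with all derivatives, $\inf\sigma>0$, and there are $0<\theta_*<\theta_1$ such that

$$
\begin{gathered}
k(0)=0,\quad k'(0)=2N,\qquad k>0\text{ on }(0,\theta_*),\quad k<0\text{ on }(\theta_*,\theta_1),\\
\int_0^{\theta_1}k=0,\qquad -k'(\theta_*)>\frac{(N-2)^2}{4}.
\end{gathered}
$$

**Lemma 2.2.1.** *Let $0<|\xi|<1$ satisfy (1.3). There is a smooth local diffeomorphism $\Psi(\theta,Z)\in\mathbb R^3$, defined for $\theta\in\mathbb R$ and $Z\in\mathbb R^2$ with $|Z|\le z_0$, and periodic in $\theta$, such that:*

1. *$\Psi(0,0)=0$, and the range of $\Psi$ is a compact set of physical tensors;*
2. *$V(\Psi)=v\,\Psi_\theta$ with a smooth function $v>0$;*
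3. *for $Z=0$ we have $|\Psi_\theta|=1$ and $\Psi_\theta\cdot\Psi_{Z_i}=0$;*
4. *$k(\theta)=2N(\Psi\cdot\Psi_\theta)(\theta,0)$ and $\sigma(\theta)=v(\theta,0)^2$ satisfy (H), and $\Psi(\theta_*,0)\neq0$.*

*Proof.* We have $V=AM+MA^T-2\operatorname{tr}(AM)M$, where

$$
A=\tfrac{\xi+1}{2}\,e_2\otimes e_1+\tfrac{\xi-1}{2}\,e_1\otimes e_2,\qquad A^2=-\omega_0^2\Pi,\qquad\omega_0=\tfrac12\sqrt{1-\xi^2}.
$$

The flow $\mathcal J_\gamma$ of $V$ therefore maps $M$ to $GMG^T/\operatorname{tr}(GMG^T)$, with $G=e^{\gamma A}$. It preserves physical tensors and has period $\pi/\omega_0$ on them. Also $V(0)=(A+A^T)/N\ne0$, so $V$ does not vanish on the orbit of $0$.

Let $\iota:\mathbb R^2\to V(0)^\perp$ be a linear isometry, and let $\gamma(\theta)$ parametrize the orbit of $0$ by arc length, with $\gamma(0)=0$. Set

$$
\Psi(\theta,Z)=\mathcal J_{\gamma(\theta)+m(\theta)\cdot Z}(\iota Z).
$$

At $Z=0$, the term $m(\theta)\cdot Z$ adds $m_i(\theta)V$ to $\Psi_{Z_i}$. So a smooth periodic choice of $m$ gives (3). Properties (1) and (2) hold for small $z_0$.

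On the orbit of $0$ put $\tau=\operatorname{tr}(\Pi GG^T)$. Since $G=\cos(\omega_0\gamma)\Pi+\omega_0^{-1}\sin(\omega_0\gamma)A$ on the range of $\Pi$, and this block has determinant one,

$$
\tau=2+(\tau_*-2)\sin^2(\omega_0\gamma),\qquad h:=|Q|^2=\frac{\tau^2+N-4}{(\tau+N-2)^2}-\frac1N .
$$

Hence

$$
\frac{dh}{d\tau}=\frac{2[(N-2)\tau-(N-4)]}{(\tau+N-2)^3}>0 .
$$

Let $\theta_*$ and $\theta_1$ correspond to $\omega_0\gamma=\pi/2$ and $\omega_0\gamma=\pi$. Since $k=N\,dh/d\theta$, it has the required signs and integral. Also $k'(0)=2N$ by (3).

At $\theta_*$ the block of $GG^T$ is $\operatorname{diag}\big(\frac{1-\xi}{1+\xi},\frac{1+\xi}{1-\xi}\big)$. This gives

$$
|V|^2=\frac{2\xi^2}{(\tau_*+N-2)^2},\qquad\frac{d\tau}{d\gamma}=0,\qquad\frac{d^2\tau}{d\gamma^2}=-2\xi^2 .
$$

So $-k'(\theta_*)=2\xi^2N|V|^{-2}\,dh/d\tau$, which is the left side of (1.3). ∎

## 3 The self-similar profile

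Put $n_j(y)=y^2\langle y\rangle^{-2-j}$ for $j=1,2$. For $X\in C^1([0,\infty))$ with $X(0)=0$ define

$$
\|X\|_*=\sup_{y>0}\frac{|yX'(y)|}{n_1(y)} .
$$

Then $|X|\le\|X\|_*\,y^2\langle y\rangle^{-2}$ and $|X(y)-X(\infty)|\le\|X\|_*/y$. We give the balls $\mathcal B_K=\{\|X\|_*\le K\}$ the topology of $C^1_{loc}([0,\infty))$.

### 3.1 The scalar equation

In this subsection $N\ge3$ and $k,\sigma$ satisfy (H). We study

$$
\theta''+\Big(\frac{N-1}{y}-\frac{y}{2\sigma(\theta)}\Big)\theta'-\frac{k(\theta)}{y^2}=\mathfrak e,\tag{3.1}
$$

where $\mathfrak e$ is continuous on $(0,\infty)$ and $|\mathfrak e|\le n_1$. Write $k=2N\theta+\theta^2k_1(\theta)$ and $\theta=y^2\varphi$. Then

$$
\varphi''+\frac{N+3}{y}\varphi'=k_1(y^2\varphi)\varphi^2+\frac{\varphi+y\varphi'/2}{\sigma(y^2\varphi)}+\frac{\mathfrak e}{y^2}.
$$

With $\varphi(0)=s$ and $\varphi'(0)=0$ this is a Volterra equation. Its solution gives a function $\theta_{s,\mathfrak e}$, which is global because $k$ is bounded and (3.1) is linear in $\theta'$. On bounded intervals, $|\theta'_{s,\mathfrak e}|\lesssim y$ and $|\theta''_{s,\mathfrak e}|\lesssim1$ uniformly for bounded $s$. The solution depends continuously in $C^1_{loc}$ on $s$ and on $\mathfrak e$, for locally uniform convergence of $\mathfrak e$ on $(0,\infty)$. We write $\theta_s=\theta_{s,0}$.

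As $s\to\infty$, $\theta_s(y/\sqrt s)$ converges in $C^1_{loc}$ to the solution $\Theta=y^2+o(y^2)$ of

$$
\Theta''+\frac{N-1}{y}\Theta'=\frac{k(\Theta)}{y^2}.
$$

Let $P(\theta)=\int_0^\theta k$. In the variable $\log y$ the equation is autonomous, and the energy $\frac12(y\Theta')^2-P(\Theta)$ decreases strictly from $0$. Hence $\Theta$ stays in $(0,\theta_1)$ and does not approach the endpoints as $y\to\infty$. By LaSalle's principle $(\Theta,y\Theta')\to(\theta_*,0)$. The last inequality in (H) says that this equilibrium is a focus. So $\Theta-\theta_*$ has infinitely many simple zeros, and

$$
\Theta_{\max}:=\max\Theta\in(\theta_*,\theta_1).
$$

Let $\sigma_1=\sup\sigma$ and $\Lambda=\sup|k'|$. Fix $Y_0\ge1$ so large that, for all values of $\theta$,

$$
c(y):=\frac{y}{2\sigma(\theta)}-\frac{N-1}{y}\ge\frac{y}{4\sigma_1}\ge2+\Lambda\qquad\text{for }y\ge Y_0 .
$$

Given a continuous function $\theta$, the only bounded solution of $\mathsf p'=c\,\mathsf p+k(\theta)/y^2+\mathfrak e$ on $[Y_0,\infty)$ is

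$$
\mathsf p[\theta,\mathfrak e](y)=-\int_y^\infty e^{-\int_y^zc}\Big(\frac{k(\theta(z))}{z^2}+\mathfrak e(z)\Big)dz .
$$

With $C_0=4\sigma_1(\sup|k|+1)$, it satisfies

$$
|\mathsf p(y)|\le\frac{4\sigma_1}{y}\sup_{z\ge y}\Big|\frac{k(\theta(z))}{z^2}+\mathfrak e(z)\Big|\le\frac{C_0}{y^2}.\tag{3.2}
$$

**Lemma 3.1.1.** *(i) There are arbitrarily large $s_+,s_-$ with $\theta'_{s_\pm}(y)\to\pm\infty$ as $y\to\infty$.*

*(ii) Let $\delta>0$. If $s$ is large enough and $\|\theta_s\|_*<\infty$, then $\theta=\theta_s$ satisfies*

$$
-\delta\le\theta\le\Theta_{\max}+\delta,\qquad|\theta(\infty)-\theta_*|\le\delta .\tag{3.3}
$$

*Proof.* Put $w=\theta_s-\theta_*$, so that $|k(\theta_s)|\le\Lambda|w|$.

(i) By uniqueness the vector $(-w,yw')$ never vanishes. Its polar angle, equal to $0$ at $y=0$, is continuous in $(y,s)$ and has positive $y$-derivative at each zero of $w$. The number of zeros of $w$ in $(0,Y_0)$ tends to infinity with $s$, by the convergence to $\Theta$. So the angle at $Y_0$ tends to infinity. Hence there are arbitrarily large $s_\pm$ with $w(Y_0)=0$ and $\pm w'(Y_0)>0$.

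Consider $s_+$. As long as $w'\ge w\ge0$ and $y\ge Y_0$, we have $w''\ge(2+\Lambda)w'-\Lambda w\ge2w'$. These inequalities therefore persist, and $w'\to+\infty$. The case of $s_-$ is symmetric.

(ii) Given $\delta_1>0$, choose $y_1$ with $|\Theta-\theta_*|+|y\Theta'|<\delta_1$ at $y_1$. For large $s$ we then have $|w|+|yw'|<\delta_1$ at $y_1/\sqrt s$, and $|\theta_s(y)-\Theta(\sqrt sy)|<\delta_1$ before that point.

While $w$ is small, $E=\frac12(yw')^2+P(\theta_*)-P(\theta_s)$ is comparable to $w^2+(yw')^2$, and

$$
E'=\frac1y\Big(\frac{y^2}{2\sigma}-(N-2)\Big)(yw')^2\le\frac{y}{\inf\sigma}E .
$$

For small $\delta_1$, Gronwall's inequality gives $|w|\lesssim\delta_1$ on $[y_1/\sqrt s,Y_0]$, with a constant independent of $s$ and $y_1$. On $[Y_0,\infty)$ we have $w'=\mathsf p[\theta_s,0]$, so (3.2) gives

$$
\sup_{y\ge Y_0}|w|\le|w(Y_0)|+\frac{2\sigma_1\Lambda}{Y_0^2}\sup_{y\ge Y_0}|w| .
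$$

The last coefficient is at most $\frac12$. Hence $|w|\lesssim\delta_1$ on $[Y_0,\infty)$ as well. ∎

The next result produces a solution that survives perturbation, with no need for nondegeneracy.

**Proposition 3.1.2.** *For every $\delta>0$ there are $\eta\in(0,1]$ and $K>0$ with the following property. Let $\mathcal Z$ be a nonempty closed convex subset of a Fréchet space. Let*

$$
\mathfrak e:\mathcal B_K\times\mathcal Z\to C(0,\infty),\qquad\mathcal T:\mathcal B_K\times\mathcal Z\to\mathcal Z
$$

*be continuous. Assume that $|\mathfrak e|\le\eta n_1$ and that $\mathcal T$ has relatively compact range. Then there is $(\theta,Z)\in\mathcal B_K\times\mathcal Z$ such that $Z=\mathcal T(\theta,Z)$, $\theta$ solves (3.1) with right side $\mathfrak e(\theta,Z)$, and (3.3) holds.*

*Proof.* Take $s_\pm$ from Lemma 3.1.1(i), so large that part (ii) applies with $\delta/2$ on the closed interval $I$ between them. Fix $Y\ge Y_0$ with $\pm\theta'_{s_\pm}(Y)>C_0+1$. For small $\eta$,

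$$
\pm\theta'_{s_\pm,\mathfrak e}(Y)>C_0\qquad\text{whenever }|\mathfrak e|\le\eta n_1 .\tag{3.4}
$$

Given $(s,\theta,Z)\in I\times\mathcal B_K\times\mathcal Z$, put $\mathfrak e=\mathfrak e(\theta,Z)$ and $\mathsf d=\theta'_{s,\mathfrak e}(Y)-\mathsf p[\theta,\mathfrak e](Y)$. Define $\hat\theta$ by $\hat\theta(0)=0$ and

$$
\hat\theta'=\theta'_{s,\mathfrak e}\ \text{ on }[0,Y],\qquad\hat\theta'=\mathsf p[\theta,\mathfrak e]+\mathsf d\,(Y+1-y)_+\ \text{ on }[Y,\infty).
$$

By (3.2), $\|\hat\theta\|_*$ is bounded by a constant depending only on $k,\sigma,N,I,Y$. We take this constant as $K$. Let $\hat s$ be the point of $I$ nearest to $s-\mathsf d\operatorname{sgn}(s_+-s_-)$.

The map $(s,\theta,Z)\mapsto(\hat s,\hat\theta,\mathcal T(\theta,Z))$ is continuous. Its range is relatively compact, since the functions $\hat\theta'$ are uniformly Lipschitz on bounded intervals. The Schauder–Tychonoff theorem gives a fixed point. By (3.2) and (3.4), $\pm\mathsf d>0$ when $s=s_\pm$, and then $\hat s\neq s$. So the fixed point has $s$ in the interior of $I$, which forces $\mathsf d=0$. Thus $\theta$ solves (3.1), and $\theta=\theta_{s,\mathfrak e}$.

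Finally, suppose that (3.3) fails for fixed points along a sequence $\eta\to0$. A subsequence converges to some $\theta_s\in\mathcal B_K$ with $s\in I$. The convergence is uniform on $[0,\infty)$, because $|\theta(y)-\theta(\infty)|\le K/y$. This contradicts Lemma 3.1.1(ii). ∎

### 3.2 A uniform linear estimate

One lemma handles both singular perturbations, with $\lambda$ small for relaxation and large for inertia.

**Lemma 3.2.1.** *Let $N\ge3$, $\lambda>0$ and $j\in\{1,2\}$, and let $h\in C(0,\infty)$ satisfy $|h|\le n_j$. The equation*

$$
\frac y2Z'-\lambda LZ=h
$$

*has a unique solution $Z=G_\lambda h$ such that $Z/y^2$ is bounded and tends to $0$ at infinity. It satisfies*

$$
|yZ'|\le C(N)\frac{y^2\langle y\rangle^{-j}}{1+\lambda+y^2}.\tag{3.5}
$$

*In particular $\|G_\lambda h\|_*\le C(N)$. For fixed $\lambda$, the map $G_\lambda$ from $\{|h|\le n_1\}$ to $C^1_{loc}([0,\infty))$ is continuous and has relatively compact range.*

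*Proof.* With $Z=y^2\varphi$, the equation is $(1+\frac12y\cdot\nabla-\lambda\Delta)\varphi=h/y^2$ in $\mathbb R^d$. The origin is removable for bounded solutions. Since $d\ge7$,

$$
\big(1+\tfrac12y\cdot\nabla-\lambda\Delta\big)\langle y\rangle^{-j}\ge\tfrac12(1+\lambda)\langle y\rangle^{-2-j}.
$$

The maximum principle gives existence, uniqueness and $|\varphi|\le2\langle y\rangle^{-j}/(1+\lambda)$. Now write the equation as

$$
\lambda\big(y^{N-1}e^{-y^2/4\lambda}Z'\big)'=y^{N-1}e^{-y^2/4\lambda}\,\tilde h,\qquad\tilde h=2N\lambda\varphi-h,
$$

where

$$
|\tilde h|\lesssim\langle y\rangle^{-j}\Big(\frac{\lambda}{1+\lambda}+\frac{y^2}{1+y^2}\Big).
$$

If $y^2\le\lambda$, we integrate from $0$ and obtain $|Z'|\lesssim y\langle y\rangle^{-j}/(1+\lambda)$.

If $y^2\ge\lambda$, we integrate from infinity. There is no boundary term, since $Z$ grows at most polynomially. For $z\ge y$ we have $|\tilde h(z)|\lesssim(z/y)^2n_j(y)$. The substitution $z^2=y^2+4\lambda t$ gives

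$$
|Z'(y)|\lesssim\frac{n_j(y)}{y}\int_0^\infty(1+4t)^{N/2}e^{-t}\,dt .
$$

This proves (3.5). For fixed $\lambda$ the equation bounds $Z''$ on bounded intervals. This gives compactness, and continuity follows from uniqueness. ∎

### 3.3 The profile of the full system

**Proposition 3.3.1.** *Under the assumptions of Theorem 1.2.1, there is a solution $U_*=(q_*,\psi_*)$ of*

$$
\frac y2U_*'=\mathbb A(U_*)LU_*\tag{3.6}
$$

*such that $U_*/y^2$ is smooth radial and $|U_*'|\lesssim\langle y\rangle^{-2}$. Moreover $q_*$ takes values in the range of $\Psi$, $q_*(\infty)\neq0$ and $\psi_*\not\equiv0$.*

*Proof.* Put $\varepsilon=\Gamma\nu$, $\kappa=\nu^{-2}$ and $U_*(y)=(q,\nu^{-1}\psi)(\sqrt\nu\,y)$. Then (3.6) becomes

$$
\frac y2q'=\varepsilon Lq+V(q)L\psi,\qquad L\psi=V(q)\cdot Lq+g,\qquad g:=\kappa\frac y2\psi' .\tag{3.7}
$$

Take $\Psi,v,k,\sigma$ from Lemma 2.2.1. Fix $\delta$ such that $\Psi(\theta,0)\ne0$ for $|\theta-\theta_*|\le\delta$, and take $\eta,K$ from Proposition 3.1.2. We look for

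$$
q=\Psi(X),\qquad X=(\theta,\varepsilon Z),\qquad\theta\in\mathcal B_K,\quad Z\in\mathcal B_{K'} .
$$

The constant $K'$ is chosen in Step 2. We assume $\varepsilon,\kappa\le1$ and $\varepsilon K'\le\min(z_0,1)$. Then $\|X\|_*+\|q\|_*\lesssim1$. Implicit constants in Steps 1–3 depend only on $N,\xi,K$.

*Step 1: inertia.* Define

$$
\psi_0(y)=\int_0^yV(q)\cdot q'\,dz,\qquad h=DV(q)[q']\cdot q'+\frac{2N}{y^2}\big(V(q)\cdot q-\psi_0\big).
$$

Since $V\cdot q-\psi_0=\int_0^yDV[q']\cdot q\,dz$, we have $|h|\lesssim n_2$. Also $\|\psi_0\|_*\lesssim1$. Set

$$
\psi=\psi_0+\kappa^{-1}G_{1/\kappa}\Big(h-\kappa\frac y2\psi_0'\Big).
$$

If $q\in C^2(0,\infty)$, then $L\psi_0=V\cdot Lq+h$, and so $\psi$ solves the second equation of (3.7). We apply (3.5) with $j=2$ to $h$, and with $j=1$ to the other term. This gives

$$
|g|\lesssim\kappa n_1+\frac{y^2\langle y\rangle^{-2}}{1+\kappa^{-1}+y^2}\lesssim\kappa^{1/2}n_1 .\tag{3.8}
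$$

The function $g$ depends continuously on $(\theta,Z)$, and $\|\psi\|_*<\infty$.

*Step 2: relaxation.* By the chain rule, $Lq=D\Psi(X)(LX+\mathcal R)$, where

$$
\mathcal R=(\mathcal R_\theta,\mathcal R_Z)=D\Psi^{-1}\Big(D^2\Psi[X',X']+\frac{2N}{y^2}\big(D\Psi\,X-\Psi\big)\Big).
$$

As $D\Psi\,X-\Psi=O(|X|^2)$, we have $|\mathcal R|\lesssim n_2$.

The vector $V$ is parallel to $\Psi_\theta$. So the $Z$-component of the first equation of (3.7), divided by $\varepsilon$, is

$$
\frac y2Z'=\varepsilon LZ+\mathcal R_Z .\tag{3.9}
$$

Define $\mathcal T(\theta,Z)=G_\varepsilon\mathcal R_Z$. By Lemma 3.2.1, $\|\mathcal T\|_*$ is bounded by a constant depending only on $N,\xi,K$. We take this constant as $K'$. Then $\mathcal T$ is a continuous map into $\mathcal B_{K'}$ with relatively compact range.

*Step 3: the equation for $\theta$.* By (3.9), the $Z$-component of $LX+\mathcal R$ equals $\frac y2Z'$. Hence

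$$
V\cdot Lq=v|\Psi_\theta|^2(L\theta+\mathcal R_\theta)+v\,\Psi_\theta\cdot\Psi_Z\,\frac y2Z' .
$$

The $\theta$-component of the first equation of (3.7) is

$$
\frac y2\theta'=\varepsilon(L\theta+\mathcal R_\theta)+v\,(V\cdot Lq+g).
$$

Let $\mathcal R^0_\theta$ be the value of $\mathcal R_\theta$ for $X=(\theta,0)$. By Lemma 2.2.1(3),

$$
L\theta+\mathcal R^0_\theta=\theta''+\frac{N-1}{y}\theta'-\frac{k(\theta)}{y^2}.
$$

With $\sigma_\varepsilon=\varepsilon+v^2|\Psi_\theta|^2$, the $\theta$-component is therefore (3.1) with

$$
\mathfrak e=\mathcal R^0_\theta-\mathcal R_\theta+\Big(\frac1{\sigma_\varepsilon}-\frac1{\sigma(\theta)}\Big)\frac y2\theta'-\frac1{\sigma_\varepsilon}\Big(v^2\,\Psi_\theta\cdot\Psi_Z\,\frac y2Z'+vg\Big).
$$

This expression contains no second derivatives and is continuous in $(\theta,Z)$. Since $\|\varepsilon Z\|_*\lesssim\varepsilon$, Lemma 2.2.1(3) gives

$$
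|\mathcal R_\theta^0-\mathcal R_\theta|\lesssim\varepsilon n_2,\qquad|\sigma_\varepsilon-\sigma(\theta)|+|\Psi_\theta\cdot\Psi_Z|\lesssim\varepsilon .
$$

Together with (3.8), this yields $|\mathfrak e|\lesssim(\varepsilon+\kappa^{1/2})n_1$.

For $\varepsilon,\kappa\le\varepsilon_0(N,\xi)$, Proposition 3.1.2 applies with $\mathcal Z=\mathcal B_{K'}$. The resulting $\theta$ and $Z$ are $C^2$ on $(0,\infty)$, so $(q,\psi)$ solves (3.7). By (3.3), $q(\infty)=\Psi(\theta(\infty),\varepsilon Z(\infty))\neq0$ if $\varepsilon_0$ is small.

*Step 4: regularity.* We have $\|U_*\|_*<\infty$. So $\varphi=U_*/y^2$ and $y\cdot\nabla\varphi$ are bounded. In $\mathbb R^d\setminus\{0\}$,

$$
\Delta\varphi=\mathbb A(|y|^2\varphi)^{-1}\big(\varphi+\tfrac12y\cdot\nabla\varphi\big).
$$

The origin is removable, and elliptic regularity shows that $\varphi$ is smooth. If $\psi\equiv0$, then $\frac y2q'=\varepsilon Lq$, and Lemma 3.2.1 gives $q\equiv0$. This is false. ∎

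## 4 Solutions of finite energy

### 4.1 Setting

Let $N\ge3$. We consider systems for $U(t,r)\in\mathbb R^l$ of the form

$$
\partial_tU=\mathbb A(U)\big(LU+r^{-2}\mathcal K(U)\big)+F(U).\tag{4.1}
$$

Here $\mathbb A,\mathcal K,F$ are smooth, $\mathbb A\zeta\cdot\zeta\ge c_0|\zeta|^2$ for some $c_0>0$, $\mathcal K(U)=O(|U|^2)$ and $F(0)=0$.

**Theorem 4.1.1.** *Suppose that $U_*(r/\sqrt{-t})$ solves (4.1) with $F=0$, that $U_*/y^2$ is smooth radial, and that $|U_*'|\lesssim\langle y\rangle^{-2}$. For every $\delta>0$ there are $T\in(0,\delta)$ and a solution $U=r^2\Phi$ of (4.1) on $[0,T)$, with $\Phi$ smooth radial and rapidly decreasing, such that:*

*(a) every value of $U$ lies within $\delta$ of the set $\{sU_*(y):0\le s\le1,\ y\ge0\}$;*

*(b) for $\widetilde U=U-U_*(r/\sqrt{T-t})$, the function $|\partial_r\widetilde U|+|\widetilde U|/r$ is bounded on $[0,T)\times(0,\infty)$;*

*(c) at $t=0$ we have $\int_0^\infty\big(|\partial_rU|^2+r^{-2}|U|^2+|U|^2\big)r^{N-1}dr\le\delta$.*

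In this section all functions are radial in $x\in\mathbb R^d$, and the singular time is $t=0$ until the final rescaling. Write $\mathbb A(U)\mathcal K(U)=\mathcal G(U)[U,U]$ and $F(U)=\mathcal F(U)U$, with $\mathcal G,\mathcal F$ smooth. For $U=|x|^2\Phi$, equation (4.1) reads $\mathcal P(\Phi)=\mathcal F(|x|^2\Phi)\Phi$, where

$$
\mathcal P(\Phi)=\partial_t\Phi-\mathbb A(|x|^2\Phi)\Delta\Phi-\mathcal G(|x|^2\Phi)[\Phi,\Phi].
$$

Fix $\alpha\in(0,1)$, and let $C^\alpha$, $C^{2+\alpha}$ be the parabolic Hölder spaces. We use two classical facts; see [10, Chapter 9] and [16, Chapter VII]. They concern operators $\partial_t-A\Delta-B_1\cdot\nabla-B_0$ whose coefficients are bounded in $C^\alpha$ and satisfy $A\zeta\cdot\zeta\ge c_0|\zeta|^2$.

- **(S1)** On time intervals of length at most $1$, the Cauchy problem is uniquely solvable in bounded functions, and its kernel has Gaussian bounds. With zero data and source $f$, we have $\|\phi\|_{C^{2+\alpha}}\lesssim\|f\|_{C^\alpha}$, uniformly in the length of the interval.
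- **(S2)** If $P'$ is a smaller backward cylinder concentric with $P$, a solution with source $f$ satisfies $\|\phi\|_{C^{2+\alpha}(P')}\lesssim\|\phi\|_{L^2(P)}+\|f\|_{C^\alpha(P)}$.

Let $\rho=(|x|^2+|t|)^{1/2}$. Given a time interval $I$, a length $\ell(z)$ and a weight $\omega(z)$, let $P_z$ be the set of points of $I\times\mathbb R^d$ at parabolic distance less than $\ell(z)/4$ from $z$. Put $\|f\|_z=\sup_{P_z}|f|+\ell^\alpha[f]_{C^\alpha(P_z)}$ and

$$
\begin{aligned}
\|\phi\|_{\mathcal X}&=\sup_z\omega^{-1}\big(\|\phi\|_z+\ell\|\nabla\phi\|_z+\ell^2\|\nabla^2\phi\|_z+\ell^2\|\partial_t\phi\|_z\big),\\
\|f\|_{\mathcal Y}&=\sup_z\ell^2\omega^{-1}\|f\|_z .
\end{aligned}
$$

We use two choices:

- $\mathcal X^\beta,\mathcal Y^\beta$, with $I=(-\infty,0)$, $\ell=\rho$ and $\omega=\rho^\beta$;
- $\mathcal X_T,\mathcal Y_T$, with $I=[-T,0)$, $\ell=\min(\rho,1)$ and $\omega=\min(\rho^\beta,\rho^{-2})$.

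The function $\Phi_*=|x|^{-2}U_*(|x|/\sqrt{-t})$ is parabolically homogeneous of degree $-2$. Near $|x|=1$, the bound on $U_*'$ shows that $\Phi_*$ is Lipschitz in $x$ and $\frac12$-Hölder in $t$, up to $t=0$. So (S2) and scaling give $\Phi_*\in\mathcal X^{-2}$.

Fix a smooth cut-off $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R=\chi(|x|/R)$ and $\Phi_R=\chi_R\Phi_*$. The linearizations of $\mathcal P$ at $\Phi_*$ and $\Phi_R$ have the form

$$
\mathcal L=\partial_t-A\Delta-B,\qquad\mathcal L_R=\partial_t-A_R\Delta-B_R .
$$

The coefficients $A$ and $B$ are homogeneous of degrees $0$ and $-2$, with $\|A\|_z+\rho^2\|B\|_z\lesssim1$. The same bound holds for $A_R,B_R$, uniformly in $R\ge4$.

Let $\vartheta=1-\chi(8\rho^2)$. We write $\mathcal L^\flat$ for the operator with coefficients $\vartheta A+(1-\vartheta)Id$ and $\vartheta B$, and define $\mathcal L_R^\flat$ in the same way. These coefficients are bounded in $C^\alpha$ up to $t=0$. They agree with the original ones for $\rho\ge\frac12$.

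### 4.2 Linear problem

**Lemma 4.2.1.** *There are $\beta\in(-1,0)$ and a bounded linear map $\mathcal S:\mathcal Y^\beta\to\mathcal X^\beta$ with $\mathcal L\mathcal S=Id$.*

*Proof.* Let $S(t)$ and $S^\flat(t)$ be the evolution operators of $\mathcal L$ and $\mathcal L^\flat$ from time $-1$. They act on bounded continuous radial functions. By (S1), $\|S^\flat(t)\|\le C_1$ for all $t\in[-1,0)$. Fix $\lambda\in(0,\frac12)$ with $\lambda^{-1/2}>C_1$, and define

$$
(\mathcal Mv)(x)=\big(S(-\lambda^2)v\big)(\lambda x).
$$

The function $(S(t)-S^\flat(t))v$ has zero data and source $(\mathcal L^\flat-\mathcal L)S^\flat(t)v$. This source is supported in $\{\rho\le\frac12\}$, hence away from $t=-1$. By (S2), its $C^\alpha$ norm for $t\le-\lambda^2$ is at most $C(\lambda)\|v\|_\infty$. By (S1), the difference at time $-\lambda^2$ is bounded in $C^2$ and has Gaussian decay.

So $\mathcal M$ is a compact perturbation of an operator of norm at most $C_1$, and its spectrum in $\{|z|>C_1\}$ is discrete. Choose $\beta\in(-1,-\frac12)$ such that the circle $|z|=\lambda^\beta$ misses the spectrum. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle.

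Let $\|f\|_{\mathcal Y^\beta}\le1$. For a solution of $\mathcal L\phi=f$ and $i\in\mathbb Z$, put $v_i(x)=\phi(-\lambda^{2i},\lambda^ix)$. Scale invariance and Duhamel's formula give

$$
v_{i+1}=\mathcal Mv_i+g_i,\qquad\|g_i\|_\infty\lesssim\lambda^{i\beta},
$$

where $g_i$ depends linearly on $f$ alone. This recursion is solved by

$$
v_i=\sum_{j<i}\mathcal M^{i-1-j}\Pi_-g_j-\sum_{j\ge i}\mathcal M^{i-1-j}\Pi_+g_j,\qquad\|v_i\|_\infty\lesssim\lambda^{i\beta}.
$$

Solving forward from each time $-\lambda^{2i}$ with these data, we obtain a solution $\phi=\mathcal Sf$ on $(-\infty,0)\times\mathbb R^d$ with $|\phi|\lesssim|t|^{\beta/2}$.

Since $\beta>-1$, this bound is locally square integrable up to $t=0$. So (S2) bounds the $C^{2+\alpha}$ norm of $\phi$ on $P_z$ whenever $\rho(z)=1$. By scaling, $\|\phi\|_{\mathcal X^\beta}\lesssim1$. ∎

We fix this value of $\beta$.

**Lemma 4.2.2.** *There is $T\in(0,1)$ such that, for all $R\ge4$, the operator $\mathcal L_R:\mathcal X_T\to\mathcal Y_T$ has a right inverse $\mathcal S_R$ with norm bounded independently of $R$. At time $-T$, every $\mathcal S_Rf$ is supported in $\{|x|\le4\}$.*

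*Proof.* All constants below are independent of $T$ and $R$. Let $\|f\|_{\mathcal Y_T}\le1$, and put

$$
\tilde f(t,x)=\chi_2(x)\,\chi\Big(\frac{|t|}{|x|^2+T}\Big)f\big(\max(t,-T),x\big).
$$

Then $\tilde f=\chi_2f$ for $t\ge-T$. On the rest of its support $\rho^2\sim|x|^2+T$, so $\|\tilde f\|_{\mathcal Y^\beta}\lesssim1$. Let $\phi_1=\mathcal S\tilde f$ and $g=f-\mathcal L_R(\chi_2\phi_1)$. Then $g=0$ for $|x|\le2$, and $\|\langle|x|\rangle^2g\|_{C^\alpha}\lesssim1$.

Solve $\mathcal L_R^\flat\phi_2=g$ with $\phi_2(-T)=0$. Applying (S1) to $\langle|x|\rangle^2\phi_2$, we bound this function in $C^{2+\alpha}$. Now set $\phi=\chi_2\phi_1+(1-\chi_{1/2})\phi_2$. Then $\|\phi\|_{\mathcal X_T}\lesssim1$ and

$$
\mathcal L_R\phi=f+A_R\big(2\nabla\chi_{1/2}\cdot\nabla\phi_2+\phi_2\Delta\chi_{1/2}\big).
$$

The functions $\phi_2$ and $\nabla\phi_2$ vanish at $t=-T$, and are Lipschitz in $x$ and $\frac12$-Hölder in $t$. Their $C^\alpha$ norms are therefore $O(T^{(1-\alpha)/2})$. The last term is supported in $\frac12\le|x|\le1$, so it has norm at most $\frac12$ in $\mathcal Y_T$ for small $T$. A Neumann series gives $\mathcal S_R$. The support statement holds because $\phi(-T)=\chi_2\phi_1(-T)$. ∎

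### 4.3 Proof of Theorem 4.1.1

Fix $T$ from Lemma 4.2.2. We first solve (4.1) with $\mu F$ in place of $F$, for small $\mu>0$. With $\Phi=\Phi_R+\phi$, it suffices to solve

$$
\phi=\mathcal S_R\Big(-\mathcal P(\Phi_R)-\mathcal Q(\phi)+\mu\mathcal F(|x|^2\Phi)\Phi\Big),\tag{4.2}
$$

where $\mathcal Q(\phi)=\mathcal P(\Phi_R+\phi)-\mathcal P(\Phi_R)-\mathcal L_R\phi$. The following estimates hold on the unit ball of $\mathcal X_T$, uniformly in $R$.

- The error $\mathcal P(\Phi_R)$ is supported in $R\le|x|\le2R$, where its $C^\alpha$ norm is $O(R^{-4})$. So its norm in $\mathcal Y_T$ is $O(R^{-2})$.
- We have $\||x|^2\phi\|_z\lesssim\rho^2\omega\|\phi\|_{\mathcal X_T}$ and $\rho^2\omega\le1$. Each term of $\mathcal Q$ is at least quadratic in $\phi$ and has weight $\rho^2\omega\cdot\omega\ell^{-2}$ or $\omega^2$. Both weights are at most $\omega\ell^{-2}$. Hence
$$
\|\mathcal Q(\phi)-\mathcal Q(\tilde\phi)\|_{\mathcal Y_T}\lesssim\big(\|\phi\|_{\mathcal X_T}+\|\tilde\phi\|_{\mathcal X_T}\big)\|\phi-\tilde\phi\|_{\mathcal X_T}.
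$$
- Since $\rho^{-2}\le\omega\ell^{-2}$, the map $\phi\mapsto\mathcal F(|x|^2\Phi)\Phi$ is bounded and Lipschitz into $\mathcal Y_T$.

Choose a small radius $\delta'\le\delta$, and then a large $R$. For all small $\mu$, the right side of (4.2) is a contraction of the ball of radius $\delta'$. Its fixed point gives a solution $U^\mu=|x|^2\Phi$ on $[-T,0)$.

Property (a) follows from $|x|^2|\phi|\le\delta'$. For (b), note that

$$
|x||\phi|+|x|^2|\nabla\phi|\lesssim\min(\rho^{1+\beta},1)\le1,
$$

and that $(1-\chi_R)U_*(r/\sqrt{-t})$ also satisfies the bound in (b).

On each interval $[-T,t_1]$ with $t_1<0$, the function $\Phi$ solves a homogeneous linear system with $C^\alpha$ coefficients and compactly supported data. By (S1) it has Gaussian decay, uniformly in $\mu$. Repeated interior Schauder estimates show that it is smooth and rapidly decreasing for $t>-T$.

Finally, put $T'=\mu T/2$ and

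$$
U(t,r)=U^\mu\Big(\frac{t-T'}{\mu},\frac r{\sqrt\mu}\Big),\qquad0\le t<T' .
$$

This function solves (4.1) and satisfies (a) and (b) with blow-up time $T'$. The integral in (c) is $O(\mu^{(N-2)/2})$. Taking $\mu$ small completes the proof. ∎

## 5 Proof of Theorems 1.2.1 and 1.2.2

*Proof of Theorem 1.2.1.* Let $U_*$ be the profile of Proposition 3.3.1. Then $U_*(r/\sqrt{T-t})$ solves (2.2) with $f=0$, and Proposition 2.1.1 gives $(u_T,Q_T)$. For fields of the form (2.1),

$$
|u|+|\nabla Q|\lesssim|\partial_rU|+|U|/r .\tag{5.1}
$$

This gives the decay of $u_*$ and $\nabla Q_*$. Since $\psi_*\not\equiv0$ and $\psi_*(0)=0$, we have $u_*\not\equiv0$. The limit $Q_\infty=\sum q_{*,i}(\infty)E_i$ is a nonzero spherical harmonic of degree two, so it is not constant. This proves (i).

For (ii), apply Theorem 4.1.1 to (2.2), with $\mathcal K=0$ and $F=-\mathbb A(U)(f(q),0)$, and then apply Proposition 2.1.1. The physical set is open and convex and contains $0$. So for small $\delta$, property (a) keeps $Q$ in a compact subset of it. By (5.1), properties (b) and (c) give the two estimates, after decreasing $\delta$.

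Away from the origin $\partial_tQ$ is bounded, so $Q(T,x)$ exists for $x\neq0$. By (b), $|Q(T,x)-Q_\infty(x/|x|)|\lesssim|x|$. Hence $Q(T)$ has no limit at the origin. ∎

**Remark 5.0.1.** No other solution in $C_tH^\infty_x$ has the same data. Indeed, let $(\bar u,\bar Q)$ be the difference of two such solutions. Test the two difference equations with $\bar u$ and $\bar Q-\Delta\bar Q$. The terms coupling $\nabla\bar u$ with $\Delta\bar Q$ cancel by (1.2). Young's inequality then gives

$$
\frac d{dt}\big(\|\bar u\|_{L^2}^2+\|\bar Q\|_{H^1}^2\big)\lesssim\|\bar u\|_{L^2}^2+\|\bar Q\|_{H^1}^2 .
$$

*Proof of Theorem 1.2.2.* We take $u=0$ and

$$
Q=\frac{\varkappa(t,r)}{L_4}\Big(e_1\otimes e_1-\frac13Id\Big).
$$

The total stress is $O(3)$-equivariant, so its divergence is a radial field and is absorbed by the pressure. By the same symmetry, $\mathbb H$ is a multiple of $e_1\otimes e_1-\frac13Id$. It can therefore be computed by varying $\varkappa$ alone.

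Put $\mathsf g=1+2\varkappa/3$. The elastic density is

$$
\frac{2}{3L_4^2}\Big(\frac12\mathsf g\,(\partial_r\varkappa)^2+\frac{3\varkappa^2-\varkappa^3}{r^2}\Big).
$$

In the variable $\theta=\int_0^\varkappa\sqrt{\mathsf g}$, the equation $\partial_tQ=\Gamma\mathbb H$ becomes

$$
\partial_t\theta=\sigma(\theta)\Big(\partial_r^2\theta+\frac2r\partial_r\theta-\frac{k(\theta)}{r^2}\Big)+F(\theta),\qquad\sigma=\Gamma\mathsf g,\qquad k=\frac{6\varkappa-3\varkappa^2}{\sqrt{\mathsf g}} .
$$

The function $F$ comes from the bulk potential, and $F(0)=0$.

Let $\theta_*$ and $\theta_1$ correspond to $\varkappa=2$ and $\varkappa=3$. Then

$$
\int_0^\theta k=3\varkappa^2-\varkappa^3,\qquad k'(0)=6,\qquad-k'(\theta_*)=\frac{18}{7}>\frac14 .
$$

After modifying $k,\sigma,F$ outside a neighbourhood of $[0,\theta_1]$, we obtain (H) for $N=3$ and a globally defined smooth $F$.

Proposition 3.1.2, with $\mathfrak e=0$ and $\mathcal Z$ a point, gives a nonzero profile satisfying (3.3). It is smooth at the origin by the argument of Step 4 in Proposition 3.3.1. Apply Theorem 4.1.1 with $\mathbb A=\sigma$ and $\mathcal K=6\theta-k$. Property (b) gives $\|\nabla Q(t)\|_{L^\infty}\sim(T-t)^{-1/2}$.

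Let $\varkappa_*\in(2,3)$ correspond to $\Theta_{\max}$. This number does not depend on any parameter. By (3.3) and (a), we can make $\varkappa$ stay in any prescribed neighbourhood of $[0,\varkappa_*]$. In particular, the modified part of the equation is never reached. The eigenvalues $1+2\varkappa/3$ and $1-\varkappa/3$ of $Id+L_4Q$ then have a positive lower bound.

Finally, $Q$ is physical exactly when $-\frac12<\varkappa/L_4<1$. For $L_4>\varkappa_*$, this holds uniformly if the neighbourhood is small enough. ∎
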